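\documentclass[a4paper]{article}
\usepackage{amsthm,amsfonts,amsmath,amssymb}

\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{dfn}[thm]{Definition}
\newtheorem{rem}[thm]{Remark}
\newtheorem{exam}[thm]{Example}

\newcommand{\Q}{\mathbb{Q}}\newcommand{\C}{\mathbb{C}}
\newcommand{\A}{\mathbb{A}}\newcommand{\Gm}{\mathbb{G}_m}
\newcommand{\I}{\mathbf{1}}\newcommand{\DM}{\mathbf{DM}}
\newcommand{\calM}{\mathcal{M}}\newcommand{\calS}{\mathcal{S}}
\newcommand{\tens}{\otimes}\newcommand{\RG}{R\Gamma}
\DeclareMathOperator{\Hom}{Hom}\DeclareMathOperator{\End}{End}

\begin{document}

\title{Kimura-finiteness over $\Q$ implies\\ Schur-finiteness in characteristic zero}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that if the Chow motives over $\Q$ are Kimura-finite, then every
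geometric motive over every field of characteristic zero is Schur-finite, and
every smooth projective surface over such a field has a Kimura-finite motive.
No standard conjecture is assumed. The proof rests on an unconditional theorem:
the weight complexes of the fibre powers of any family grow at most
exponentially. It follows, also unconditionally, that a suitable Young
symmetrizer of any smooth projective family extends to a homologically trivial
cycle on a compactification of the total space.
\end{abstract}

A motive is Schur-finite if some Schur functor kills it. It is Kimura-finite if
it is the sum of a motive killed by an exterior power and a motive killed by a
symmetric power. Kimura \cite{kimura} and O'Sullivan conjectured that all Chow
motives are Kimura-finite. Mazza \cite{mazza} showed that Schur-finiteness,
unlike Kimura-finiteness, passes to cones. So for mixed motives one conjectures
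Schur-finiteness. Both conjectures hold for the Chow motives generated by
curves. The preprint \cite{oai} proves them for complex surfaces with $p_g=0$,
and \cite{ff} proves them for further families of K3 surfaces.

Algebraic cycles are expected to be much simpler over number fields than over
$\C$, so one would like to reduce such conjectures to $\Q$. Specialization goes
the wrong way, since a relation which holds in every closed fibre of a family
need not hold in the generic fibre. The reductions in the literature start from
other hypotheses. Ayoub \cite{ayoub17} observes that conservativity of
realizations for all \emph{mixed} motives passes from $\Q$ to its extensions.
That hypothesis contains the standard conjecture of Lefschetz type. M.~Saito
\cite{saito} derives Bloch's conjecture over $\C$ from the injectivity of
Abel--Jacobi maps over number fields. In another direction, Ayoub
\cite{ayoub07} derives Schur-finiteness from the conservativity of nearby
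cycles.

Our main result (\ref{main} and \ref{surfaces}) needs only Kimura's conjecture
over $\Q$, and in fact only its consequence for nilpotence.

\medskip\noindent\textbf{Theorem.}
\emph{Suppose that homologically trivial endomorphisms of Chow motives over $\Q$
are nilpotent; this holds if these motives are Kimura-finite. Let $K$ be any
field of characteristic zero. Then every object of $\DM_{gm}(K,\Q)$ is
Schur-finite, and the motive of every smooth projective surface over $K$ is
Kimura-finite.}
\medskip

This is a reduction: we do not prove either conjecture outright. The results of
the first four sections are unconditional.

The difficulty is the following. A large Young symmetrizer is homologically
trivial on the fibres of a family. To use a hypothesis over $\Q$, we must make
it homologically trivial on a compactified total space. The correction terms are
Hodge classes on the boundary, and their algebraicity is the conjecture isolated
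by Voisin in \cite{voisin}. We get around this by counting. We attach to a mixed
motive a size, and show that the size of an $n$-th fibre power is at most $C^n$.
A Schur functor which occurs with larger multiplicity must then have size zero.
The comparison of $C^n$ with $n!$ comes from Deligne \cite[0.5]{deligne}, who
applies it to lengths in an abelian category. The weight complexes are those of
Gillet--Soul\'e and Bondarko, and our use of radicals and boundary motives owes
much to Wildeshaus \cite{wild}. The new ingredient is the exponential bound.

Sections 1 and 2 set up Schur functors and the size. Section 3 proves the bound.
In section 4 we apply it to families of Chow motives, and in section 5 we prove
the theorem above.

\section{Definitions and basic properties}

Throughout, $k$ is an algebraically closed subfield of $\C$, and a variety is a
reduced separated scheme of finite type over $k$. All motives and Chow groups
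have rational coefficients.

We write $\DM(T)$ for the category of constructible motives over $T$ \cite{cd}.
For a field $K$, this is Voevodsky's $\DM_{gm}(K,\Q)$. We use the six operations
freely, with base change, the projection formula, localization, homotopy
invariance and duality. We also use continuity: objects, morphisms and relations
over a generic point extend to a neighbourhood of it. In characteristic zero
$\DM(K)$ is rigid, and it is generated as a thick subcategory by the Tate twists
of motives of smooth projective varieties. Pullback to an algebraic extension of
$K$ is conservative, by continuity and transfers. All of this is in \cite{cd}.
The $\ell$-adic realization commutes with the six operations \cite{ayoub14}.

If $p:T\to\operatorname{Spec}k$ is a variety and $F$ is in $\DM(T)$, we put
\[ \RG(T,F)=p_*F,\qquad \RG_c(T,F)=p_!F. \]
These are motives over $k$, and we omit $F$ when $F=\I$. For $Y$ smooth and
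projective, $h(Y)=\RG(Y)$ is its Chow motive. For a motive $M$ over a field,
$H(M)$ is its total $\ell$-adic cohomology and $b(M)=\dim H(M)$. The $n$-th fibre
power of $X\to S$ is written $X^n_S$.

\begin{dfn}
(See \cite{deligne,mazza}.) Let $\lambda$ be a partition of $n$. Let
$c_\lambda\in\Q[\Sigma_n]$ be its idempotent Young symmetrizer, and $d_\lambda$
the dimension of the corresponding irreducible representation. For a motive $F$
put $S_\lambda F=c_\lambda(F^{\tens n})$, so that
\begin{equation}\label{schurweyl}
F^{\tens n}\cong\bigoplus_{|\lambda|=n}(S_\lambda F)^{\oplus d_\lambda}.
\end{equation}
The motive $F$ is \textbf{Schur-finite} if $S_\lambda F=0$ for some $\lambda$. It
is \textbf{Kimura-finite} if $F=F_+\oplus F_-$ with
$\Lambda^nF_+=Sym^nF_-=0$ for some $n$.
\end{dfn}

\begin{lem}\label{large}
Let $C\geq1$. For all large $n$ there is a partition $\lambda$ of $n$ with
$d_\lambda^2>C^n$.
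\end{lem}

\begin{proof}
There are at most $2^n$ partitions of $n$, and $\sum d_\lambda^2=n!$.
\end{proof}

\begin{lem}\label{detect}
Let $T$ be a smooth connected variety and let $N\in\DM(T)$ be dualizable. Then
$\RG(T,N\tens N^\vee)$ is dual to $\RG_c(T,N\tens N^\vee)$ up to twist and shift.
If they vanish, then $N=0$.
\end{lem}

\begin{proof}
The first assertion is Poincar\'e duality for the self-dual object
$N\tens N^\vee$. The second follows from $\End(N)=\Hom(\I,\RG(T,N\tens N^\vee))$.
\end{proof}

\section{Chain complexes and weights}

Let $\calM_r$ and $\calM_h$ be the categories of pure motives modulo rational and
homological equivalence. We quote the following result.

\begin{thm}\label{wc}
(See \cite{gs,bon09,bon10,aoki}.) Let $L$ be an algebraically closed field of
characteristic zero. There is a conservative exact tensor functor
$t:\DM(L)\to K^b(\calM_r(L))$ which is the identity on Chow motives and has the
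following properties.
\begin{enumerate}
\item The cohomology of the complex $H(t(M))$ has total dimension $b(M)$.
\item Let $W=Y-D$, with $Y$ smooth projective and $D$ a strict normal crossing
divisor. Let $D^{(i)}$ be the disjoint union of the $i$-fold intersections of the
components of $D$. Then
\begin{align*}
t(\RG_c(W))&=[\,h(Y)\to h(D^{(1)})\to h(D^{(2)})\to\cdots\,],\\
t(\RG(W))&=[\,\cdots\to h(D^{(1)})(-1)[-2]\to h(Y)\,].
\end{align*}
In both cases $h(Y)$ is in degree $0$. The differentials are given by
restrictions and by Gysin maps respectively, and $\RG(Y)\to\RG(W)$ corresponds to
the inclusion of the last term.
\end{enumerate}
\end{thm}

Property 1 is the degeneration of the weight spectral sequence at $E_2$.

We now work over $k$. The category $\calM_h$ is pseudo-abelian, and its Hom spaces
are finite-dimensional over $\Q$ by comparison with singular cohomology. Hence it
is a Krull--Schmidt category. Recall that a morphism is \emph{radical} if none of
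its components between indecomposable summands is invertible. The radical
morphisms form an ideal. Every morphism is the direct sum of an isomorphism and a
radical morphism.

A bounded complex in $\calM_h$ is \emph{minimal} if its differentials are radical.
Splitting off invertible components, we can write any bounded complex as the sum
of a minimal complex and a contractible one. A homotopy equivalence between
minimal complexes is an isomorphism, because $1+ds+sd$ is invertible for every
homotopy $s$.

\begin{dfn}
For $M$ in $\DM(k)$, let $m(M)$ be the minimal complex homotopy equivalent to the
image of $t(M)$ in $K^b(\calM_h)$. The \textbf{size} of $M$ is the integer
\[ |M|=\sum_i b\bigl(m(M)^i\bigr). \]
\end{dfn}

\begin{lem}\label{size}
The size is invariant under shifts, twists and duality. We have
$m(M\oplus M')\cong m(M)\oplus m(M')$, so the size is additive on direct sums. If
$M'\to M\to M''\to M'[1]$ is a triangle, then $|M|\leq|M'|+|M''|$. Finally,
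$|M|=0$ if and only if $t(M)$ becomes contractible in $\calM_h$.
\end{lem}

\begin{proof}
Shifts, twists, duals and sums of minimal complexes are minimal. In a triangle,
$m(M)$ is a direct summand of the cone of a chain map $m(M'')[-1]\to m(M')$. The
last assertion holds because $H$ is faithful on $\calM_h$.
\end{proof}

\begin{exam}\label{cone}
By \ref{wc}, $b(M)\leq|M|$. Suppose that a morphism of Chow motives induces an
isomorphism on cohomology but has no inverse in $\calM_h$. Then its cone has
$b=0$ and positive size. A hard Lefschetz map for which the standard conjecture
fails would be such a morphism. So we may not assume that $|M|=b(M)$.
\end{exam}

The next lemma says that the failure of this equality is controlled by the
boundary.

\begin{lem}\label{boundary}
Let $M_-\to M_+\to B\to M_-[1]$ be a triangle in $\DM(k)$. Suppose that $m(M_-)$
is concentrated in degrees $\geq0$ and $m(M_+)$ in degrees $\leq0$. Then
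\[ |M_-|\leq b(M_-)+2|B|. \]
\end{lem}

\begin{proof}
Put $P=m(M_-)$ and $Q=m(M_+)$. The first arrow gives a chain map $P\to Q$ whose
only component is $u:P^0\to Q^0$. Write $P^0=I\oplus P'$ and $Q^0=I\oplus Q'$,
with $u$ the sum of the identity of $I$ and a radical morphism.

In the cone of this chain map, every component of the differential is radical,
except for the identity of $I$. Cancel the two copies of $I$. This changes the
remaining differential by a composite of radical morphisms, so the result is
minimal. It is therefore $m(B)$, and it still contains all the $P^i$ with
$i\geq1$. Hence $\sum_{i\geq1}b(P^i)\leq|B|$.

By \ref{wc}, the kernel of $H(P^0)\to H(P^1)$ has dimension at most $b(M_-)$. So
$b(P^0)\leq b(M_-)+b(P^1)\leq b(M_-)+|B|$. Now add the two estimates.
\end{proof}

\section{The growth of fibre powers}

\begin{dfn}
Let $T$ be a variety. An object $F$ of $\DM(T)$ is \textbf{moderate} if there is a
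constant $C$ such that $|\RG_c(T,F^{\tens n})|\leq C^n$ for all $n\geq1$.
\end{dfn}

If $F=g_!\I$ for a morphism $g:Z\to T$, then $\RG_c(T,F^{\tens n})=\RG_c(Z^n_T)$.
The purpose of this section is to prove that every object is moderate. We start
with some formal reductions.

\begin{lem}\label{formal}
Let $F$ and $G$ be objects of $\DM(T)$.
\begin{enumerate}
\item Let $T'\subseteq T$ be open, and suppose that $F|_{T-T'}$ is moderate. Then
$F$ is moderate if and only if $F|_{T'}$ is.
\item If $\pi:T'\to T$ is finite, \'etale and surjective, and $\pi^*F$ is moderate,
then so is $F$.
\item If $G$ is moderate and $F$ lies in the thick subcategory generated by the
twists of $G$, then $F$ is moderate.
\end{enumerate}
\end{lem}

\begin{proof}
We use \ref{size}. The first part follows from the localization triangle. For the
second, $F^{\tens n}$ is a direct summand of $\pi_!\pi^*F^{\tens n}$. In the third,
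$F$ is a direct summand of an iterated extension $F'$ of some number $r$ of
objects $G(i)[j]$. Then $(F')^{\tens n}$ is an iterated extension of $r^n$ objects
$G^{\tens n}(i)[j]$.
\end{proof}

\begin{dfn}\label{ss}
Let $f:X\to S$ be a surjective morphism of smooth connected projective varieties,
and let $E\subset S$ be a strict normal crossing divisor. We call $f$
\textbf{semistable} if the following holds at every closed point $x$ of $X$. Let
$t_1,\dots,t_r$ be equations, on a neighbourhood $S'$ of $f(x)$, of the components
of $E$ through $f(x)$. Then on a neighbourhood $W$ of $x$ there are functions
$x_i$ vanishing at $x$, indexed by a disjoint union $I=I_1\sqcup\dots\sqcup I_r$,
such that
\[ f^*t_j=\prod_{i\in I_j}x_i\qquad(1\leq j\leq r) \]
and the resulting morphism $W\to S'\times_{\A^r}\A^I$ is smooth.
\end{dfn}

Such a morphism is flat, and it is smooth over $U=S-E$. The following theorem was
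conjectured by Abramovich and Karu \cite{ak}, and proved by Adiprasito, Liu and
Temkin \cite{alt}.

\begin{thm}\label{ssred}
Let $K$ be a finitely generated extension of $k$, and let $X_0$ be a geometrically
integral projective variety over $K$. There is a semistable morphism $f:X\to S$
such that $k(S)$ is a finite extension of $K$ and the generic fibre of $f$ has a
birational morphism to $X_0\times_Kk(S)$.
\end{thm}

\begin{exam}
Consider a family of nodal curves, given locally by $t=xy$. Its $n$-th fibre power
has the singularity $x_1y_1=\dots=x_ny_n$, which is the toric variety of the cone
over an $n$-cube. The cube has normalized volume $n!$, so a toric resolution has
at least $n!$ fixed points. This is too many for \ref{large}. For this reason we
will not resolve the fibre powers.
\end{exam}

We need Springer's contraction principle, whose usual proof works for motives.

\begin{lem}\label{contract}
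Let $\Gm$ act linearly on an affine space with positive weights. Let $V$ be an
invariant closed subscheme containing the origin $i:\{0\}\to V$, and let
$j:V^\circ\to V$ be an invariant open subscheme. Then
$i^*j_*\I\cong\RG(V^\circ)$.
\end{lem}

\begin{proof}
Let $G$ be the extension by zero of the restriction of $j_*\I$ to $V-\{0\}$. By
localization, we must show that $\RG(V,G)=0$.

The action extends to $a:\A^1\times V\to V$. Let $q:\A^1\times V\to V$ be the
projection. Over $\Gm\times V$, smooth base change identifies $a^*G$ with $q^*G$,
and this identification is the identity over $1\in\Gm$. Over $0\in\A^1$, the
object $a^*G$ vanishes. Hence $a^*G$ is an extension by zero, and we obtain a
morphism $a^*G\to q^*G$. Consider the composite
\[ \RG(V,G)\to\RG(\A^1\times V,a^*G)\to\RG(\A^1\times V,q^*G). \]
By homotopy invariance, restriction to $0$ and restriction to $1$ are the same
isomorphism from the last term to $\RG(V,G)$. The first makes the composite zero,
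and the second makes it the identity.
\end{proof}

By a stratification we mean a finite ordered partition into locally closed
subvarieties, each open in the complement of the earlier ones. A motive is then an
iterated extension of its restrictions to the strata, extended by zero.

\begin{prop}\label{local}
Let $f:X\to S$ be semistable, and let $j_n:X^n_U\to X^n_S$ be the inclusion. There
are a stratification of $E$ and, for each of its strata $T$, a stratification
$Z_1,\dots,Z_m$ of $f^{-1}(T)$, with the following property. For every $n\geq1$
and every $\alpha\in\{1,\dots,m\}^n$, the restriction of $j_{n*}\I$ to
\[ Z_\alpha=Z_{\alpha_1}\times_T\dots\times_TZ_{\alpha_n} \]
is a direct sum of at most $2^{n\dim X}$ objects of the form $\I(-a)[-a]$.
\end{prop}

\begin{proof}
By noetherian induction, we may stratify $E$ so that each stratum $T$ has the
following description. There are an open set $S'\subseteq S$ and a smooth morphism
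$(t_1,\dots,t_r):S'\to\A^r$ such that the components of $E\cap S'$ are the divisors
$t_j=0$, and $T$ lies in the fibre over the origin. In the same way we stratify
$f^{-1}(T)$ so that each $Z_e$ lies in a chart
$W_e\to S'\times_{\A^r}\A^{I(e)}$ as in \ref{ss}, and all the functions $x_i$ of
this chart vanish on $Z_e$. None of these choices depends on $n$.

Now fix $\alpha$, and put
\[ W_\alpha=W_{\alpha_1}\times_{S'}\dots\times_{S'}W_{\alpha_n},\qquad
V=\A^{I(\alpha_1)}\times_{\A^r}\dots\times_{\A^r}\A^{I(\alpha_n)}. \]
Then $W_\alpha$ is a neighbourhood of $Z_\alpha$ in $X^n_S$. The composite
$\phi:W_\alpha\to S'\times_{\A^r}V\to V$ is smooth, and it sends $Z_\alpha$ to the
origin. Let $j:V^\circ\to V$ be the open subscheme $t_1\cdots t_r\neq0$. Then
$\phi^{-1}(V^\circ)=W_\alpha\cap X^n_U$. By smooth base change, the restriction of
$j_{n*}\I$ to $Z_\alpha$ is the constant motive given by the fibre of $j_*\I$ at the
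origin.

Choose a common multiple $w$ of the cardinalities of the sets $I_j(e)$, and give
the variable $x_i$ the weight $w/\#I_j(e)$ for $i\in I_j(e)$. This defines an
action of $\Gm$ on $V$ with positive weights which preserves $V^\circ$. By
\ref{contract}, the fibre in question is $\RG(V^\circ)$.

On $V^\circ$ we may solve each equation $t_j=\prod x_i$ for one of the $x_i$.
Therefore $V^\circ$ is a split torus, of dimension
\[ c=r+\sum_{s=1}^n\bigl(\#I(\alpha_s)-r\bigr)\leq n\dim X. \]
So $\RG(V^\circ)=(\I\oplus\I(-1)[-1])^{\tens c}$.
\end{proof}

\begin{thm}\label{growth}
For every variety $T$, every object of $\DM(T)$ is moderate.
\end{thm}

\begin{proof}
We use induction on $d=\dim T$, starting from the empty variety. Assume the
theorem in dimensions less than $d$.

First let $f:X\to S$ be semistable with $\dim S=d$, and let $G$ be the restriction
of $f_*\I$ to $U$. We claim that $G$ is moderate. Since $X^n_S$ is proper, there is
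a triangle
\[ \RG_c(X^n_U)\to\RG(X^n_U)\to B_n\to\RG_c(X^n_U)[1],\qquad
B_n=\RG_c(X^n_E,j_{n*}\I). \]
Since $X^n_U$ is smooth, \ref{wc} shows that \ref{boundary} applies. Thus
\begin{equation}\label{estimate}
|\RG_c(U,G^{\tens n})|\leq b(\RG_c(X^n_U))+2|B_n|.
\end{equation}

The space $U(\C)$ has the homotopy type of a finite complex, with $c_0$ cells say.
Let $\beta$ be the total Betti number of a fibre of $f$ over $U$. By Poincar\'e
duality and the Leray spectral sequence, the first term on the right of
(\ref{estimate}) is at most $c_0\beta^n$.

For the second term we use \ref{local}. For each stratum $T'$ of $E$, let $g_{T'}$
be the morphism $Z_1\sqcup\dots\sqcup Z_m\to T'$. The $Z_\alpha$, in lexicographic
order, stratify $X^n_{T'}$. By \ref{size},
\[ |B_n|\leq2^{n\dim X}\sum_{T'}\sum_\alpha|\RG_c(Z_\alpha)|
=2^{n\dim X}\sum_{T'}\bigl|\RG_c\bigl(T',(g_{T'!}\I)^{\tens n}\bigr)\bigr|. \]
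The finitely many $T'$ and $g_{T'}$ do not depend on $n$, and $\dim T'<d$. So the
right side grows at most exponentially, by induction. This proves the claim.

Now let $T$ have dimension $d$ and let $F$ be in $\DM(T)$. By induction and
\ref{formal}, we may replace $T$ by a dense open subset, or by a finite \'etale
cover of such a subset. So we may assume that $T$ is irreducible, and we may
replace $K=k(T)$ by any finite extension.

The generic fibre $F_K$ lies in the thick subcategory generated by the twists of
finitely many motives $h(X_i)$, with $X_i$ smooth and projective over $K$. After
extending $K$, we may assume that each $X_i$ is geometrically connected and has a
rational point. Then each $h(X_i)$ is a direct summand of $h(X_0)$, where $X_0$ is
the product of the $X_i$. Apply \ref{ssred} to $X_0$, and replace $K$ by $k(S)$.
Now $h(X_0)$ is a direct summand of $h(X_K)=G_K$. By continuity, we may assume
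that $T$ is an open subset of $U$ and that $F$ lies in the thick subcategory
generated by the twists of $G|_T$. We conclude by the claim and \ref{formal}.
\end{proof}

\begin{cor}\label{sizezero}
Let $T$ be a smooth connected variety and let $F\in\DM(T)$ be dualizable. Put
$A_\lambda=S_\lambda F\tens(S_\lambda F)^\vee$. There is a constant $C$ such that
\[ |\RG_c(T,A_\lambda)|=|\RG(T,A_\lambda)|=0 \]
whenever $d_\lambda^2>C^{|\lambda|}$.
\end{cor}

\begin{proof}
Let $C$ be the constant given by \ref{growth} for $F\tens F^\vee$, and put
$n=|\lambda|$. By (\ref{schurweyl}), the sum of $d_\lambda^2$ copies of $A_\lambda$
is a direct summand of $(F\tens F^\vee)^{\tens n}$. Hence
\[ d_\lambda^2\,|\RG_c(T,A_\lambda)|\leq C^n. \]
As the size is an integer, it is zero. For $\RG$ we use \ref{detect} and
\ref{size}.
\end{proof}

\section{Applications to Chow motives}

Let $U$ be a smooth connected quasi-projective variety, and let $f:X\to U$ be smooth
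and projective of relative dimension $d$. Replacing each permutation by its graph,
we regard $c_\lambda$ as an element of $CH^{nd}(X^{2n}_U)$, where $n=|\lambda|$. The
Schur-finiteness conjecture predicts that this cycle is zero for some $\lambda$. We
prove unconditionally that there is no cohomological obstruction to this, even on
a compactification.

\begin{thm}\label{extend}
There is a constant $C$, depending only on $f$, with the following property. Let
$\lambda$ be a partition of $n$ with $d_\lambda^2>C^n$, and let $Y$ be a smooth
projective compactification of $X^{2n}_U$. Then $c_\lambda$ is the restriction of a
homologically trivial cycle on $Y$. Such partitions exist for all large $n$.
\end{thm}

\begin{proof}
Put $W=X^{2n}_U$ and $F=f_*\I$, and take $C$ from \ref{sizezero}. Since we can push
cycles forward, we may assume that $D=Y-W$ is a strict normal crossing divisor. We
have $F^\vee=F(d)[2d]$, so that
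\[ \RG\bigl(U,F^{\tens n}\tens(F^{\tens n})^\vee\bigr)=\RG(W)(nd)[2nd]. \]
The cycle $c_\lambda$ is the morphism from $\I$ to this motive which corresponds to
the projector of $F^{\tens n}$ onto $S_\lambda F$. It factors through
$\RG(U,A_\lambda)$, which has size zero. Therefore $t(c_\lambda)$ is null-homotopic
in $\calM_h$.

Let $z\in CH^{nd}(Y)$ be any extension of $c_\lambda$. By \ref{wc}, $t(c_\lambda)$ is
the chain map given by $z$ in degree $0$. A null-homotopy is a cycle $\gamma$ on
$D^{(1)}$ whose image $i_*\gamma$ in $Y$ is homologous to $z$. So $z-i_*\gamma$ is
the required cycle. The last assertion is \ref{large}.
\end{proof}

\begin{rem}
The content of \ref{extend} is that $\gamma$ is algebraic. For a general cycle whose
class is supported on $D$, the existence of such a $\gamma$ is conjectured in
\cite{voisin}, where it is deduced from the standard conjecture of Lefschetz type.
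\end{rem}

\section{Applications to the category $\DM$}

\begin{dfn}
We say that a field $L$ satisfies \textbf{nilpotence} if every homologically trivial
endomorphism of a Chow motive over $L$ is nilpotent.
\end{dfn}

By \cite[7.5]{kimura}, homologically trivial endomorphisms of a Kimura-finite Chow
motive are nilpotent. So Kimura's conjecture over $L$ implies nilpotence.

\begin{lem}\label{qbar}
If $\Q$ satisfies nilpotence, then so does $\bar\Q$.
\end{lem}

\begin{proof}
A self-correspondence over $\bar\Q$ comes from a smooth projective variety $X$ over a
number field $L$. Regard $X$ as a scheme over $\Q$. Then $X\times_LX$ is open and
closed in $X\times_\Q X$, and this gives an injective homomorphism of rings of
correspondences. It preserves homological triviality, because the vanishing of an
$\ell$-adic cycle class is invariant under Galois conjugation.
\end{proof}

\begin{lem}\label{faithful}
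Let $M$ be a motive over an algebraically closed field of characteristic zero.
Suppose that $t(M)$ is represented by a complex $P$ which becomes contractible in
$\calM_h$, and that homologically trivial endomorphisms of the $P^i$ are nilpotent.
Then $M=0$. In particular, if $k$ satisfies nilpotence, then every object of
$\DM(k)$ of size zero vanishes.
\end{lem}

\begin{proof}
Lift a contracting homotopy to a family of morphisms $s$ in $\calM_r$. In each degree,
$ds+sd$ differs from the identity by a nilpotent endomorphism. So it is a
null-homotopic automorphism of $P$. Hence $t(M)=0$, and $t$ is conservative.
\end{proof}

\begin{thm}\label{main}
Suppose that $\Q$ satisfies nilpotence. Then for every field $K$ of characteristic
zero, every object of $\DM_{gm}(K,\Q)$ is Schur-finite.
\end{thm}

\begin{proof}
Take $k=\bar\Q$, which satisfies nilpotence by \ref{qbar}. Pullback to an algebraic
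extension is a conservative tensor functor, so we may assume that $K$ contains $k$.
By continuity and rigidity, a given motive over $K$ is the pullback of a dualizable
object $F$ on a smooth connected variety $T$ over $k$.

By \ref{large} and \ref{sizezero}, there is a partition $\lambda$ such that
$\RG_c(T,A_\lambda)$ has size zero. By \ref{faithful} this motive vanishes. By
\ref{detect}, $S_\lambda F=0$.
\end{proof}

\subsection{The motives of surfaces}

The partition found in \ref{main} depends on the sizes of boundary motives, and not
only on the Betti numbers of the given motive. Example \ref{cone} explains why the
argument gives Schur-finiteness rather than Kimura-finiteness. For products of
surfaces the standard conjectures are known, and we can do better.

For an algebraically closed field $L$, let $\calS(L)\subseteq\DM(L)$ be the thick
tensor subcategory generated by the Tate motives and the motives of smooth projective
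varieties of dimension at most $2$. By resolution of singularities and localization,
it contains the motive with compact support of every variety over $L$ of dimension at
most $2$.

\begin{lem}\label{conserv}
(Cf. \cite{wild} for motives of abelian type.) Let $L$ be an algebraically closed
subfield of $\C$ over which all smooth projective surfaces have Kimura-finite
motives. If $M$ is in $\calS(L)$ and $H(M)=0$, then $M=0$.
\end{lem}

\begin{proof}
Let $\mathcal{C}\subseteq\calM_r(L)$ be the pseudo-abelian tensor subcategory with the
same generators as $\calS(L)$. Its objects are Kimura-finite \cite{kimura}. The
weight structure restricts to $\calS(L)$ with heart $\mathcal{C}$
\cite[4.3.2]{bon10}, so $t(M)$ is represented by a complex $P$ in $\mathcal{C}$.

The standard conjecture of Lefschetz type holds for products of curves and surfaces.
In characteristic zero it follows that homological and numerical equivalence agree on
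them \cite{kleiman}. So the image of $\mathcal{C}$ in $\calM_h$ is a semisimple abelian
category \cite{jannsen}, on which $H$ is exact and faithful. By \ref{wc}, the complex
$H(P)$ is acyclic. Therefore $P$ becomes contractible in $\calM_h$, and \ref{faithful}
applies.
\end{proof}

\begin{lem}\label{lift}
Let $U$ be a smooth connected variety with function field $K$, and let $g:Y\to U$ be
smooth and projective. Every direct summand of $h(Y_K)$ extends to a direct summand of
$g_*\I$.
\end{lem}

\begin{proof}
The homomorphism $\End(g_*\I)\to\End(h(Y_K))$ is a restriction of Chow groups, so it is
onto. It suffices to show that its kernel is a nil ideal, since idempotents then lift.

An element of the kernel vanishes at every point of $U$, by specialization of cycles.
By continuity, it vanishes on each stratum of some stratification of $U$. The
localization triangles show that it is nilpotent.
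\end{proof}

\begin{thm}\label{surfaces}
Suppose that $\Q$ satisfies nilpotence. Then every smooth projective surface over a
field of characteristic zero has a Kimura-finite motive.
\end{thm}

\begin{proof}
The motive of a surface $X_0$ is the sum of two motives $M_+$ and $M_-$, whose
cohomology lies in even and in odd degrees respectively \cite{kmp}. Large exterior
powers of $M_+$ and large symmetric powers of $M_-$ have no cohomology. So it suffices
to prove that any direct summand $N_0$ of $h(X_0)^{\tens n}$ with $H(N_0)=0$ is zero.

Take $k=\bar\Q$. We may assume that $X_0$ is geometrically connected, and that $X_0$
and $N_0$ are defined over a finitely generated extension $K$ of $k$. We use induction
on the transcendence degree of $K$. By \ref{ssred}, we may assume that $X_0$ is the
generic fibre of a semistable morphism $f:X\to S$. Let $j:U\to S$ be the inclusion and
$G=(f_*\I)|_U$. By \ref{lift}, $N_0$ extends to a direct summand $N$ of $G^{\tens n}$.
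Its realization is lisse and generically zero, hence zero. Put $A=N\tens N^\vee$, which
is a direct summand of $G^{\tens2n}(2n)[4n]$.

We claim that $j_*A$ vanishes along $E$. Let $s$ be a point of the scheme $E$, and let
$L$ be an algebraic closure of its residue field. By proper base change, the fibre of
$j_*G^{\tens2n}$ over $L$ is the direct image of $j_{2n*}\I$ from the fibre of
$X^{2n}_S$. By \ref{local}, it is an iterated extension of shifts and twists of the
motives with compact support of the products
\[ (Z_{\alpha_1})_L\times\dots\times(Z_{\alpha_{2n}})_L. \]
Since $f$ is flat, each factor has dimension at most $2$. Thus the fibre of
$j_*G^{\tens2n}$ lies in $\calS(L)$, and so does the fibre of $j_*A$. The latter has no
cohomology, because realization commutes with $j_*$. The field $L$ has smaller
transcendence degree than $K$, so \ref{conserv} applies by induction, and the fibre of
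$j_*A$ is zero. Since $s$ was arbitrary, the claim follows.

Consequently $\RG_c(U,A)\to\RG(U,A)$ is an isomorphism. These motives are direct
summands of $\RG_c(X^{2n}_U)(2n)[4n]$ and $\RG(X^{2n}_U)(2n)[4n]$. By \ref{wc} and
\ref{size}, their minimal complexes lie in degrees $\geq0$ and $\leq0$ respectively.
Now \ref{boundary} gives
\[ |\RG_c(U,A)|\leq b(\RG_c(U,A))=0. \]
By \ref{qbar}, \ref{faithful} and \ref{detect}, we get $N=0$. The argument includes the
start of the induction, where $S$ is a point and $E$ is empty.
\end{proof}

We end with the nilpotent form of the generalized Bloch conjecture, for surfaces of
any geometric genus.

\begin{cor}
Suppose that $\Q$ satisfies nilpotence. Let $X$ be a smooth projective complex surface,
and let $\Gamma\in CH^2(X\times X)$ act as zero on holomorphic $2$-forms. Then $\Gamma$
acts nilpotently on the Albanese kernel of $X$.
\end{cor}

\begin{proof}
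The action on the Albanese kernel is that of the endomorphism which $\Gamma$ induces on
the transcendental motive $t_2(X)$ \cite{kmp}. The cohomology of $t_2(X)$ is the
smallest rational Hodge substructure containing $H^{2,0}(X)$, so this endomorphism is
homologically trivial. It is nilpotent by \ref{surfaces} and \cite[7.5]{kimura}.
\end{proof}

\end{document}
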